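\documentclass{article}
\usepackage{amsmath,amssymb}

\begin{document}

\title{Compact $G_{2}$-manifolds from gluing along a non-K\"ahler threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\newcommand{\bC}{{\bf C}}
\newcommand{\bR}{{\bf R}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\bP}{{\bf P}}
\newcommand{\cN}{{\cal N}}
\newcommand{\ep}{\epsilon}
\newcommand{\hth}{\hat{\theta}}
\newcommand{\tF}{\tilde{F}}
\newcommand{\tq}{\tilde{q}}
\newcommand{\tu}{\tilde{u}}
\newcommand{\uu}{\underline{u}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{question}{Question}

\section{Introduction}

This paper gives a new construction of compact $7$-manifolds with holonomy $G_{2}$. The starting point is Donaldson's study \cite{D} of $G_{2}$-manifolds with boundary. He shows that a hypersurface whose induced $SL(3,\bC)$-structure is integrable is minimal, and that a torsion-free cobordism between two integrable structures is a product. The twisted connected sums of Kovalev \cite{K}, and their extensions \cite{CHNP2}, \cite{N}, are built around such a product, whose cross-section is the K\"ahler threefold $T^{2}\times K3$. We replace this by a non-trivial torus bundle over a K3 surface, which has an integrable structure but is not K\"ahler. One half of our manifold is a non-trivial circle bundle. The other is the product of a circle with a Calabi-Yau manifold with boundary, found by solving a Dirichlet problem. The general boundary value problem and the Torelli question of \cite{D} are not settled here.

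Section 2 sets out the data and states the main result, Theorem 1. In Section 3 we construct the Calabi-Yau half. Its metric is collapsed, and the main point is that a crude, sub-exponential, curvature bound is both accessible and sufficient. In Section 4 we extend the structure over the circle bundle and finish the proof. In Section 5 we obtain examples from Fano threefolds. One of them is $2$-connected with first Pontryagin class divisible by $7$, so it is not diffeomorphic to any twisted or extra-twisted connected sum.

\section{Basics}

\subsection{The construction}

For a positive $3$-form $\phi$ we write $\Theta(\phi)=*_{\phi}\phi$. The structure is torsion-free if $\phi$ and $\Theta(\phi)$ are closed. An $SU(3)$-structure $(\omega,\Omega)$, with $\omega^{3}=\frac{3}{2}\re\Omega\wedge\im\Omega$, and a transverse $1$-form $e$ give
\begin{equation}\label{su3}
\phi=e\wedge\omega+\re\Omega,\qquad \Theta(\phi)=\tfrac{1}{2}\omega^{2}-e\wedge\im\Omega .
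\end{equation}

Let $X$ be the K3 manifold, with a hyperk\"ahler triple $\omega_{1},\omega_{2},\omega_{3}$. Let $X_{+}$ be the complex surface with K\"ahler form $\omega_{1}$ and holomorphic form $\omega_{2}+i\omega_{3}$. Let $X_{-}$ be the one with K\"ahler form $\omega_{2}$ and holomorphic form $\omega_{1}-i\omega_{3}$. We suppose that $X_{\pm}$ are embedded as anticanonical divisors in smooth projective threefolds $Z_{\pm}$ and put $V_{\pm}=Z_{\pm}\setminus X_{\pm}$. Let $F\in H^{2}(X;\bZ)$ be the first Chern class of the normal bundle of $X_{+}$. Our hypotheses are as follows.

\begin{enumerate}
\item[(A)] $Z_{+}$ is simply connected and is a conic bundle. That is, there is a morphism $\pi$ onto a smooth projective surface $S$, with connected fibres, for which $-K_{Z_{+}}$ is relatively ample. The restriction of $\pi$ to $X_{+}$ is finite, hence a double cover. The class $F$ is primitive and $[\omega_{1}]=a+F$, where $a$ is the pull-back of a K\"ahler class on $S$.
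\item[(B)] $X_{-}$ is a reduced fibre of a morphism $Z_{-}\rightarrow\bP^{1}$, the manifold $V_{-}$ is simply connected, and the kernel of $H^{2}(Z_{-};\bR)\rightarrow H^{2}(X;\bR)$ is spanned by $[X_{-}]$. The class $[\omega_{2}]$ is the restriction of a K\"ahler class on $Z_{-}$.
\item[(C)] The classes $F$ and $[\omega_{2}]$ are the restrictions of classes $\tF\in H^{2}(Z_{-};\bZ)$ and $k\in H^{2}(Z_{-};\bR)$ with $\tF\cup k=0$.
\end{enumerate}

The class $k$ need not be K\"ahler. By the circle bundle with a given class we mean the principal $\bR/\bZ$-bundle with that Chern class, signs being fixed so that the class is represented by $d\theta$ for a connection $\theta$. Let $P\rightarrow X$ be the circle bundle with class $F$. Let $M_{-}\rightarrow V_{-}$ be the circle bundle with class $\tF$ and let $M_{+}=S^{1}\times V_{+}$. The end of $V_{+}$ has cross-section $P$ and that of $V_{-}$ has cross-section $S^{1}\times X$. So both $M_{+}$ and $M_{-}$ have an end with cross-section
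$$\Sigma=S^{1}\times P,$$
and we glue them to form a closed $7$-manifold $M$. We write $\sigma\in\bR/\bZ$ for the co-ordinate on the factor $S^{1}$.

\begin{thm}
Under hypotheses (A), (B), (C) the manifold $M$ is simply connected and admits Riemannian metrics with holonomy $G_{2}$.
\end{thm}

The first assertion is easy. Since $F$ is primitive, $P$ is simply connected. Hence $\pi_{1}(V_{+})=\pi_{1}(Z_{+})$ and $\pi_{1}(M_{-})=\pi_{1}(V_{-})$ are trivial, and the remaining circle in $M_{+}$ is contractible in $M_{-}$. A torsion-free structure on a closed simply connected $7$-manifold has holonomy $G_{2}$ \cite{J}, so our task is to find one.

\

{\bf Remarks}
\begin{itemize}
\item In the usual twisted connected sum both normal bundles are trivial and both halves are as in (B).
\item The class $F$ has type $(1,1)$ on both $X_{+}$ and $X_{-}$, so it is anti-self-dual. If $d\theta$ is harmonic then $(d\sigma-i\theta)\wedge(\omega_{1}+i\omega_{2})$ is closed. This makes $\Sigma$ one of the non-K\"ahler threefolds of Goldstein and Prokushkin \cite{GP}.
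\item Condition (C) is the analogue of the one used by Foscolo, Haskins and Nordstr\"om \cite{FHN} for circle bundles over asymptotically conical threefolds. Our neck is a variant of the Calabi ansatz, related to the metrics of Apostolov and Salamon \cite{AS}. Necks of this kind occur in the degenerations of Hein, Sun, Viaclovsky and Zhang \cite{HSVZ} and of Sun and Zhang \cite{SZ}, where the metric is described everywhere by gluing. We will not need such a description.
\end{itemize}

\subsection{Results that we quote}

Besides Yau's theorem and standard elliptic theory, including the Fredholm theory on manifolds with cylindrical ends \cite{LM}, the proof uses the following.

\begin{enumerate}
\item (Guan and Li \cite[Theorem 1.1]{GL}.) Let $\alpha$ be a real $(1,1)$-form and $\nu$ a volume form on a compact complex $n$-manifold with smooth boundary. Suppose that $\uu$ is smooth, with $\alpha+dd^{c}\uu>0$ and $(\alpha+dd^{c}\uu)^{n}\geq\nu$. Then there is a smooth $u$ with the same boundary values, with $\alpha+dd^{c}u>0$ and $(\alpha+dd^{c}u)^{n}=\nu$.
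\item (Eyssidieux, Guedj and Zeriahi \cite{EGZ}; see also \cite{DP}.) Let $(Z,\omega_{Z})$ be a compact K\"ahler threefold mapping onto a compact K\"ahler surface, and let $\alpha$ be the pull-back of a K\"ahler form. If $0<\ep\leq1$ and $\alpha+\ep\omega_{Z}+dd^{c}\xi$ is a K\"ahler form with cube $\ep f\omega_{Z}^{3}$, then the oscillation of $\xi$ is bounded in terms of $\Vert f\Vert_{L^{p}}$, for any fixed $p>1$, independently of $\ep$.
\item (Savin \cite{S}.) Let $u_{0},u$ be smooth plurisubharmonic solutions of the equation $\det u_{i\bar{j}}=1$ on a ball. If $\Vert u-u_{0}\Vert_{C^{0}}$ is small enough then $\Vert u-u_{0}\Vert_{C^{j}}\leq C_{j}\Vert u-u_{0}\Vert_{C^{0}}$ on a smaller ball. The constants depend only on bounds for $u_{0}$.
\item (Sherman and Weinkove \cite[Theorem 1.1]{SW}.) If a Ricci-flat K\"ahler metric on the unit ball lies between $\Lambda^{-1}$ and $\Lambda$ times the Euclidean metric, then its curvature on the ball of radius $1/2$ is at most $C\Lambda^{4}$.
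\item (Haskins, Hein and Nordstr\"om \cite{HHN}; see \cite[Theorem 3.4]{CHNP2}.) Under (B) there is a Calabi-Yau structure $(\omega_{-},\Omega_{-})$ on $V_{-}$ which converges exponentially, with all derivatives, on the end $[0,\infty)\times S^{1}\times X$ to
$$\omega_{\infty}=dr\wedge d\sigma+\omega_{2},\qquad \Omega_{\infty}=(d\sigma-i\,dr)\wedge(\omega_{1}-i\omega_{3}).$$
\item (Joyce \cite[Theorem 11.6.1]{J}.) There is an $\ell_{0}>0$ with the following property. Let $\phi$ be a closed $G_{2}$-structure on a closed manifold, with injectivity radius at least $\ell$ and curvature at most $\ell^{-2}$ in norm, where $\ell\leq\ell_{0}$. Suppose that a $3$-form $\upsilon$ satisfies $d^{*}\upsilon=d^{*}\phi$ and
$$\Vert\upsilon\Vert_{L^{2}}\leq\ell^{4},\qquad \Vert\upsilon\Vert_{C^{0}}\leq\ell^{1/2},\qquad\Vert d^{*}\upsilon\Vert_{L^{14}}\leq1.$$
Then the manifold has a torsion-free $G_{2}$-structure.
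\end{enumerate}

We will have a small parameter $\ep$, the length of the fibres of $M_{-}$. The letters $C,c$ denote positive constants independent of $\ep$. The plan is to bound the curvature by $\exp(C\ep^{-9/10})$ and the torsion by $\exp(-c\ep^{-19/20})$, and then to apply item 6.

\section{Calabi-Yau manifolds with boundary}

\subsection{The model}

In this section we write $Z,V$ for $Z_{+},V_{+}$, and $d^{c}=i(\overline{\partial}-\partial)$. Let $\alpha$ be the pull-back of a K\"ahler form on $S$, representing $a$. Choose a Hermitian metric on $K_{Z}^{-1}$, with Chern form $\gamma$, such that $\omega_{Z}=\gamma+C_{0}\alpha$ is a K\"ahler form for some $C_{0}$. Let $s$ be a section defining $X$, with $|s|\leq1$, and set
$$t=-\frac{1}{2\pi}\log|s|,\qquad z=\ep t.$$
Thus $dd^{c}t=\gamma$ on $V$.

Let $\cN$ be the normal bundle of $X$ minus the zero section. The function $t$ is defined in the same way on $\cN$, where $\theta=d^{c}t$ is a connection on $P$ with curvature $\gamma|_{X}$. Let $\Omega$ be the meromorphic $3$-form on $Z$ with a simple pole along $X$ and leading term
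$$\Omega_{\cN}=\ep(\theta-i\,dt)\wedge(\omega_{2}+i\omega_{3}).$$
We put $\nu=\frac{3}{2}\re\Omega\wedge\im\Omega$ and study the equation
\begin{equation}\label{MA}
(\alpha+dd^{c}u)^{3}=\nu .
\end{equation}

Choose a smooth retraction of a neighbourhood of $X$ onto $X$, covered by a unitary map of $K_{Z}^{-1}$. Then $s$ identifies the end of $V$ with an end of $\cN$, preserving $t$. In local co-ordinates $(x_{1},x_{2},\log s)$ this map is the identity up to $O(|s|)$. So the complex structure and the forms $\alpha,\gamma,\ep^{-1}\Omega$ agree with their counterparts on $\cN$ up to $O(|s|)$, with all derivatives, in a fixed cylindrical metric.

The classes $a$ and $a+F$ are K\"ahler on $X_{+}$, so $a+\mu F$ is K\"ahler for $\mu$ in an interval $[-2\mu_{0},1+2\mu_{0}]$. Yau's theorem gives functions $q_{\mu}$ on $X$, depending smoothly on $\mu$, such that $\varpi_{\mu}=\alpha+\mu\gamma+dd^{c}q_{\mu}$ is a K\"ahler form with
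$$\varpi_{\mu}^{2}=v(\mu)\,\omega_{1}^{2},\qquad v(\mu)=\frac{(a+\mu F)^{2}}{(a+F)^{2}}.$$
In particular $\varpi_{1}=\omega_{1}$. Let $G''=v$, with $G(0)=G'(0)=0$. For small $\ep$ we define functions $\mu$ and $u_{\ep}$ of $(x,t)$ by a Legendre transform:
$$t=\ep^{-2}G'(\mu)-\partial_{\mu}q_{\mu}(x),\qquad u_{\ep}=\mu t+q_{\mu}(x)-\ep^{-2}G(\mu).$$
On $\cN$ we have $d^{c}u_{\ep}=\mu\theta+d^{c}_{X}q_{\mu}$, and hence
\begin{equation}\label{model}
\omega_{\ep}=\alpha+dd^{c}u_{\ep}=\varpi_{\mu}+W\,d\mu\wedge d^{c}\mu,
\end{equation}
where $W=\ep^{-2}v-\partial_{\mu}^{2}q_{\mu}$ and $W\,d\mu=dt+d_{X}\partial_{\mu}q_{\mu}$. The cube of this form is $3vW^{-1}\omega_{1}^{2}\wedge dt\wedge\theta$, so
\begin{equation}\label{approx}
\omega_{\ep}^{3}=(1+O(\ep^{2}))\,\nu .
\end{equation}

Put $t_{0}=\log(1/\ep)$, $z_{*}=G'(1)/\ep$ and $z_{R}=G'(1+\mu_{0})/\ep$. We work on the compact manifold with boundary $\{z\leq z_{R}\}\subset V$. For $t\geq t_{0}$ we have $\ep^{-2}|s|\leq\ep^{4}$, so $\omega_{\ep}=\alpha+dd^{c}u_{\ep}$ is positive and satisfies (\ref{approx}) on this part of $V$ too.

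We call the region $z\geq1$ the {\it neck}. Its circle fibres have length of order $\ep$. By (\ref{model}), the local covers obtained by unwrapping these circles have uniformly bounded geometry, and (\ref{approx}) holds with all derivatives. All local estimates in the neck are made on these covers. The use of item 3 on such covers follows Y. Li \cite{L}.

\subsection{Barriers}

Set
$$\delta=\ep^{1/4},\qquad\kappa=\ep^{1/5}.$$
All maxima of functions below are regularised maxima, with a sufficiently small parameter. By the concavity of $\det^{1/3}$ this operation preserves strict subsolutions of (\ref{MA}).

We first extend $u_{\ep}$ inwards. By uniqueness, $q_{0}$ is invariant under the covering involution of $X$. So it descends to an $\alpha$-plurisubharmonic function on $S$, which is H\"older continuous with exponent $1/2$. Approximate this to within $\ep^{3}$ by a smooth $\alpha$-plurisubharmonic function on $S$, and let $\tq$ be the pull-back to $Z$. For $t\geq t_{0}$ we have $|s|^{1/2}\leq\ep^{3}$. If also $z\leq10$ then $\mu=\ep z/v(0)+O(\ep^{2})$, and we find that
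$$u_{\ep}=\tq+\frac{z^{2}}{2v(0)}+O(\ep z).$$
Thus $u_{\ep}$ is less than $\tq+2\ep^{2}t_{0}^{2}/v(0)$ near $t=t_{0}$ and is greater near $t=3t_{0}$. Taking the maximum in between, we get a smooth $\alpha$-plurisubharmonic function $\tu_{\ep}$ on $\{z\leq z_{R}\}$ which equals $u_{\ep}$ for $t\geq3t_{0}$ and satisfies
\begin{equation}\label{core}
\tu_{\ep}=\tq+\frac{z^{2}}{2v(0)}+O(\ep)\qquad(z\leq10).
\end{equation}

Next define $g(z)$ by $g(1)=0$ and $g'=\kappa e^{B\ep z}$, for a fixed large $B$. Then $\kappa\leq g'\leq C\kappa$ and
$$dd^{c}g=\ep g'\,(B\,dz\wedge d^{c}z+\gamma).$$
For $t\geq t_{0}$ this form has $\omega_{\ep}$-norm $O(\ep\kappa)$ and trace at least $\ep\kappa$. Since $\ep\kappa\gg\ep^{2}$ we get
\begin{equation}\label{bar}
(\omega_{\ep}-dd^{c}g)^{3}<\nu<(\omega_{\ep}+dd^{c}g)^{3}\qquad(t\geq t_{0}).
\end{equation}

\begin{lem}
There is a smooth strict subsolution $\uu$ of (\ref{MA}) on $\{z\leq z_{R}\}$ which equals $u_{\ep}+g$ for $z\geq2$ and has $|\uu-\tu_{\ep}-g|\leq C\kappa$ everywhere.
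\end{lem}

To see this, use Yau's theorem on $Z$ to solve
$$(\alpha+\ep\gamma+dd^{c}\xi)^{3}=\ep\left(\frac{C_{1}\ep^{1/4}}{|s|^{2}+\ep^{40}}+c_{\ep}\right)\omega_{Z}^{3},\qquad\sup\xi=0.$$
Here $C_{1}$ is a fixed large number and $c_{\ep}$ is determined by the total volume. For $p=201/200$ the first term in the bracket has $L^{p}$ norm $O(\ep^{1/4-40/201})$, which tends to $0$. So $c_{\ep}$ has a positive limit, and $|\xi|\leq C$ by item 2. On $\{z\leq2\}$ set
$$u'=(1-\delta)\,\tu_{\ep'}+\delta(\ep t+\xi),\qquad\ep'=(1+2\delta)\ep .$$
Then $\alpha+dd^{c}u'$ is the sum of the non-negative form $(1-\delta)(\alpha+dd^{c}\tu_{\ep'})$ and the positive form $\delta(\alpha+\ep\gamma+dd^{c}\xi)$. For $t\geq3t_{0}$ the cube of the first is $(1-\delta)^{3}(1+2\delta)^{2}(1+O(\ep^{2}))\nu>\nu$. For $t\leq3t_{0}$ we have $|s|^{2}\geq\ep^{40}$, so the cube of the second is at least $\frac{1}{2}C_{1}\ep^{2}|s|^{-2}\omega_{Z}^{3}>\nu$. Thus $u'$ is a strict subsolution. By (\ref{core}), $|u'-\tu_{\ep}|\leq C\delta\ll\kappa$. So $u'$ is greater than $u_{\ep}+g$ near $z=1/2$ and is less for $z\geq3/2$. We define $\uu$ by taking the maximum in between.

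\

By item 1 there is now a solution $u$ of (\ref{MA}) with $u=\uu$ on the boundary. We write
$$\omega=\alpha+dd^{c}u,\qquad w=u-\tu_{\ep},$$
and let $w^{+}(z),w^{-}(z)$ be the maximum and minimum of $w$ on a level set of $z$.

\begin{lem}
If $2\leq z'\leq z_{R}$ then on $\{z\leq z'\}$ we have
$$w^{-}(z')-C\kappa(1+z'-z)\ \leq\ w\ \leq\ w^{+}(z')+C\kappa(1+z'-z).$$
\end{lem}

Since $\uu$ is a strict subsolution, $u-\uu$ has no interior local minimum. With Lemma 1 this gives the lower bound.

For the upper bound, (\ref{bar}) shows that $w+g$ has no interior local maximum in $z\geq\delta/2$. The function $u-\tq$ is strictly subharmonic on the fibres of $\pi$, which are curves, so its maximum over $\{z\leq\delta\}$ is attained where $z=\delta$. By (\ref{core}) it follows that $w\leq w^{+}(\delta)+C\delta^{2}$ on this set. So for $z\leq\delta/2$,
$$w+g\leq w^{+}(\delta)+g(\delta)+C\delta^{2}-\kappa\delta/2<w^{+}(\delta)+g(\delta).$$
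Hence the maximum of $w+g$ over $\{z\leq z'\}$ is attained where $z=z'$, as required.

\subsection{Estimates in the neck}

\begin{prop}
The oscillation of $w$ on any set $\{z'-10\leq z\leq z'\}$ is at most $C\kappa$. For $3\leq z\leq z_{R}-1$ all derivatives of $w$ of positive order are $O(\kappa)$.
\end{prop}

Write $o(z)=w^{+}(z)-w^{-}(z)$, so that $o(z_{R})=0$. Let $3\leq z_{0}\leq z_{R}-2$. By Lemma 2 the oscillation of $w$ on $\{|z-z_{0}|\leq2\}$ is at most $o(z_{0}+2)+C\kappa$. By (\ref{approx}) and the implicit function theorem, the local potentials of $\omega_{\ep}$ are within $O(\ep^{2})$ of exact solutions. So if $o(z_{0}+2)$ is below a fixed threshold we can apply item 3 to see that $\omega$ is close to $\omega_{\ep}$, with derivatives, for $|z-z_{0}|\leq1$. In that region $w$ then satisfies a uniformly elliptic linear equation, with no zeroth order term and with right hand side $O(\ep^{2})$. The level set $z=z_{0}$ is connected and has bounded diameter. So the Harnack inequality, applied to $\sup w-w$ and $w-\inf w$, gives a fixed $c_{1}<1$ with
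$$o(z_{0})\leq c_{1}\,o(z_{0}+2)+C\kappa .$$
By induction $o(z_{R}-2j)\leq C\kappa/(1-c_{1})$ as long as $z_{R}-2j\geq3$, and for small $\ep$ this stays below the threshold. Lemma 2 now gives the first statement and item 3 gives the second.

\subsection{Estimates in the core}

One expects that for small $z$ the metric contains a family of ALF spaces along the branch curve of $X\rightarrow S$. We bypass this geometry with the next result.

\begin{prop}
On $\{z\leq4\}$ the curvature of $\omega$ and the reciprocal of its injectivity radius are at most $\exp(C\ep^{-9/10})$.
\end{prop}

The form $h=\omega_{Z}+dt\wedge d^{c}t$ defines a Hermitian metric of bounded geometry on $V$. It extends to a smooth metric on the bundle $TZ(-\log X)$, so its curvature is bounded by a multiple of $\omega_{Z}$. We regard the identity as a holomorphic section of ${\rm Hom}((TV,\omega),(TV,h))$. Since $\omega$ is Ricci-flat, the Chern-Lu inequality gives
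\begin{equation}\label{CL}
\Delta\log\tr_{\omega}h\geq-C_{2}\,\tr_{\omega}\omega_{Z},
\end{equation}
where $\Delta=\tr_{\omega}dd^{c}$. Let $l=\kappa^{1/2}$ and
$$U(z)=\frac{z^{2}-l^{2}e^{-z/l}}{2v(0)},\qquad u''=(1-C_{3}\ep)\,\tq+U(z).$$
For $z\leq5$ we have $cl\leq U'\leq C$ and $U''\geq c$. So if $C_{3}$ is large then
$$\alpha+dd^{c}u''\ \geq\ C_{3}\ep\alpha+\ep U'\gamma+\ep^{2}U''dt\wedge d^{c}t\ \geq\ c_{2}(\ep l\,\omega_{Z}+\ep^{2}h).$$
Put $b=C_{2}/(c_{2}\ep l)$. Then (\ref{CL}) gives
$$\Delta\left(\log\tr_{\omega}h+b(u''-u)\right)\geq b\,(c_{2}\ep^{2}\,\tr_{\omega}h-3).$$
Consider the maximum over $\{z\leq5\}$ of the function in the bracket on the left. If it is at an interior point then $\tr_{\omega}h\leq C\ep^{-2}$ at that point. The same bound holds on the boundary, by Proposition 1. By (\ref{core}) and Proposition 1, the oscillation of $u''-u$ is $O(\kappa+l^{2})=O(\kappa)$. So throughout $\{z\leq5\}$,
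$$\log\tr_{\omega}h\leq C\log(1/\ep)+\frac{C\kappa}{\ep l}\leq C\ep^{-9/10}.$$
Since $\omega^{3}$ is comparable to $\ep^{2}h^{3}$, the metrics $\omega$ and $h$ are equivalent up to a factor $\exp(C\ep^{-9/10})$. Item 4 gives the curvature bound. The equivalence also gives a lower bound on the volumes of small balls, so the injectivity radius bound follows from \cite{CGT}.

\section{Circle bundles}

\subsection{The boundary data}

Let $\phi_{+}$ and $\psi_{+}=\Theta(\phi_{+})$ be the closed forms on $S^{1}\times\{z\leq z_{R}\}$ defined by $(\omega,\Omega)$ and $e=d\sigma$ in (\ref{su3}). Set
$$T=\ep^{-19/20},\qquad\tau=\ep T=\ep^{1/20}.$$
We examine these forms on the region $|z-z_{*}|\leq2T$, where $\mu=1+O(\tau)$.

First, they are nearly invariant under the circle action on $\cN$. Let $f$ be the derivative of $w$ along the generator of this action. For $z\geq3$ the function $u$ solves the invariant equation on $\cN$ up to an error $O(e^{-c/\ep})$. So $f$ solves a uniformly elliptic linear equation with right hand side of that size. It has mean zero on each orbit, and the orbits have length $O(\ep)$. Hence the interior gradient estimate gives
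$$\sup_{z=z_{0}}|f|\leq C\ep\Big(\sup_{|z-z_{0}|\leq1}|f|+e^{-c/\ep}\Big).$$
Our region is at distance at least $c/\ep$ from both ends of the neck. Iterating, we see that $f=O(e^{-c/\ep})$ there, with all derivatives.

Let $u_{\cN}$ be the average of $u$ over the circle and let $\omega_{\cN}=\alpha+dd^{c}u_{\cN}$, computed on $\cN$. Define invariant closed forms
$$\phi_{\cN}=d\sigma\wedge\omega_{\cN}+\re\Omega_{\cN},\qquad\psi_{\cN}=\tfrac{1}{2}\omega_{\cN}^{2}-d\sigma\wedge\im\Omega_{\cN}.$$
The differences between $\alpha,\Omega$ and their counterparts on $\cN$ are closed and decay exponentially in $t$, so they have exponentially decaying primitives. It follows that $\phi_{+}-\phi_{\cN}$ and $\psi_{+}-\psi_{\cN}$ have primitives which are $O(e^{-c/\ep})$, with all derivatives. In particular $\Theta(\phi_{\cN})-\psi_{\cN}=O(e^{-c/\ep})$.

The function $\tilde{\mu}=\partial_{t}u_{\cN}=\mu+O(\ep\kappa)$ is a moment map for $\omega_{\cN}$. On a level set of $\tilde{\mu}$ the form $d^{c}u_{\cN}-\tilde{\mu}\theta$ is pulled back from $X$. So on that level set $\omega_{\cN}$ is the pull-back of a form in the class $a+\tilde{\mu}F$. For a constant $r_{0}$, to be chosen, we use
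$$r=r_{0}+(1-\tilde{\mu})/\ep$$
as a co-ordinate in place of $z$. We have $dr=-dz+O(\tau)$. In this way part of the neck of $M_{+}$ is identified with $[0,T]\times\Sigma$, which we regard as part of the end of $M_{-}$.

Extend $\theta$ to a connection on the circle bundle over $Z_{-}$ which is pulled back from $X$ for $r\geq0$, and write $\gamma$ now for its curvature. Let $\hth=\ep\theta$ and let $\iota$ be contraction with the vertical vector field on which $\hth=1$. We identify invariant forms on $M_{-}$ with invariant forms on the product $S^{1}\times V_{-}$, taking $\hth$ to the unit $1$-form on the circle. This preserves all algebraic operations and defines our norms. The exterior derivative of $M_{-}$ becomes
$$d_{\ep}=d+\ep\gamma\wedge\iota .$$
Let $(\phi_{0},\psi_{0})$ and $(\phi_{\infty},\psi_{\infty})$ be given by (\ref{su3}), with $e=\hth$, for $(\omega_{-},\Omega_{-})$ and $(\omega_{\infty},\Omega_{\infty})$ respectively. By (\ref{model}) and Proposition 1,
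$$\omega_{\cN}=\omega_{1}-dr\wedge\hth+O(\tau),\qquad\Omega_{\cN}=(\hth+i\,dr)\wedge(\omega_{2}+i\omega_{3})+O(\tau).$$
So $\phi_{\cN}-\phi_{\infty}$ and $\psi_{\cN}-\psi_{\infty}$ are $O(\tau)$, with all derivatives. Since $\iota\omega_{\cN}=dr$ and $\iota\Omega_{\cN}=\omega_{2}+i\omega_{3}$ exactly, we also have
\begin{equation}\label{iota}
\iota(\phi_{\cN}-\phi_{\infty})=0,\qquad\iota(\psi_{\cN}-\psi_{\infty})=dr\wedge(\omega_{\cN}-\omega_{1}).
\end{equation}

\subsection{Extending closed forms}

Fix a small $\lambda>0$. We call a form {\it decaying} if it lies in the weighted H\"older space $e^{-\lambda r}C^{3,1/2}$, and we measure it in that norm. A closed decaying form defines a class in compactly supported cohomology. If the class vanishes there is a decaying primitive, given by a bounded linear operator. By (B), $H^{5}_{c}(V_{-})=0$ and $H^{2}_{c}(V_{-})$ is spanned by $d(\chi\,d\sigma)$. Here $\chi(r)$ is a cut-off function, equal to $0$ for $r\leq1$ and to $1$ for $r\geq2$. The notation $\{r\leq T\}$ includes the compact part of $M_{-}$.

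\begin{prop}
For a suitable $r_{0}$, independent of $\ep$, there are $d_{\ep}$-closed invariant forms $\phi_{1}=\phi_{0}+O(\tau)$ and $\psi_{1}=\psi_{0}+O(\tau)$ on $\{r\leq T\}$ such that, for $r\geq2$,
$$\phi_{1}=\phi_{\cN}+(\phi_{0}-\phi_{\infty}-\xi),\qquad\psi_{1}=\psi_{\cN}+(\psi_{0}-\psi_{\infty}-\xi').$$
Here $\xi,\xi'$ are decaying forms of norm $O(\tau)$, and the terms in brackets are $d_{\ep}$-closed on the whole region $r\geq2$.
\end{prop}

This is where (C) is used. Let $\phi'=\phi_{0}+\chi(\phi_{\cN}-\phi_{\infty})$. Then
$$E=d_{\ep}\phi'=\ep\gamma\wedge(\omega_{-}-\chi\omega_{\infty})+d\chi\wedge(\phi_{\cN}-\phi_{\infty}).$$
By (\ref{iota}) this formula defines a closed decaying $4$-form on all of $V_{-}$, of norm $O(\tau)$. Every class in $H^{2}(V_{-})$ is represented by a closed form $y$ on $Z_{-}$ which is pulled back from $X$ for $r\geq0$. We compute the integral of $E\wedge y$.

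The form $\omega_{-}-\chi\,dr\wedge d\sigma$ is closed and asymptotic to $\omega_{2}$. So it defines a class on $Z_{-}$ which, by (B), is $k+m[X_{-}]$ for some real $m$. Since $\gamma\wedge\omega_{2}\wedge y=0$ on the end, the first term of $E$ contributes
$$\ep\,\tF\cup(k+m[X_{-}])\cup y=\ep m\,F\cdot y .$$
On a level set of $r$ the form $\phi_{\cN}-\phi_{\infty}$ is $d\sigma\wedge(\omega_{\cN}-\omega_{1})$ plus a $3$-form on $X$, and $\omega_{\cN}-\omega_{1}$ has class $(\tilde{\mu}-1)F=\ep(r_{0}-r)F$. Therefore
$$\int_{V_{-}}E\wedge y=\ep\Big(m+r_{0}-\int r\chi'(r)\,dr\Big)F\cdot y .$$
We choose $r_{0}$ so that the bracket vanishes. By Poincar\'e duality $E=d\xi$, with $\xi$ as stated, and we take $\phi_{1}=\phi'-\xi$.

The closed form $\iota(\psi_{\cN}-\psi_{\infty})$ vanishes on the level sets of $r$, by (\ref{iota}). So for $1\leq r\leq2$ it equals $d\beta$ with $\beta=O(\tau)$. Let
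$$\psi'=\psi_{0}+\chi(\psi_{\cN}-\psi_{\infty})+\hth\wedge d\chi\wedge\beta .$$
Then $\iota\psi'$ is closed, so $d_{\ep}\psi'$ is a closed $5$-form on the base. It equals $\ep\gamma\wedge\iota(\psi_{0}-\psi_{\infty})$ for $r\geq2$, so it extends to a decaying form of norm $O(\tau)$. Since $H^{5}_{c}(V_{-})=0$ this form is $d\xi'$, and we take $\psi_{1}=\psi'-\xi'$.

\

Using $\Theta(\phi_{0})=\psi_{0}$ and $\Theta(\phi_{\infty})=\psi_{\infty}$, Taylor's theorem now gives
\begin{equation}\label{err}
\Theta(\phi_{1})-\psi_{1}=O(\tau e^{-\lambda r})+O(e^{-c/\ep})\qquad(r\leq T).
\end{equation}

\subsection{Reducing the torsion}

\begin{prop}
There are decaying $d_{\ep}$-closed forms $\eta,\zeta$ on $M_{-}$, of norm $O(\tau)$, such that $\Theta(\phi_{1}+\eta)-(\psi_{1}+\zeta)$ is $O(e^{-\lambda T/2})$ in $C^{3}$ on $\{r\leq T-2\}$.
\end{prop}

The space of $d_{\ep}$-closed forms changes discontinuously at $\ep=0$, so we begin by choosing a subspace which does not. Let ${\cal B}$ be the Banach space of quadruples $x=(b,\eta_{3},\zeta_{3},\zeta_{4})$ of forms on $V_{-}$, where $b$ is a $1$-form with $b$ and $db$ decaying, and the others are closed decaying forms of the indicated degrees. Let $R$ be a bounded operator giving primitives of closed decaying $5$-forms. Then
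$$\eta=d_{\ep}(\hth\wedge b)+\eta_{3},\qquad\zeta=\zeta_{4}+\hth\wedge\zeta_{3}-\ep R(\gamma\wedge\zeta_{3})$$
are $d_{\ep}$-closed. When $\ep=0$ we obtain all pairs of closed decaying invariant forms for which $\iota\eta$ is trivial in $H^{2}_{c}(V_{-})$.

Let $\chi_{T}$ be a cut-off function equal to $1$ for $r\leq T-1$ and $0$ for $r\geq T$. Put $\hat{\phi}=\phi_{0}+\chi_{T}(\phi_{1}-\phi_{0})$ and
$$Q=\chi_{T}(\Theta(\phi_{1})-\psi_{1})+\Theta(\hat{\phi}+\eta)-\Theta(\hat{\phi})-\zeta .$$
Decompose this into types with respect to $\phi_{0}$, as $Q=f\psi_{0}+\beta\wedge\phi_{0}+Q_{27}$. We solve the equations
\begin{equation}\label{gauge}
Q_{27}=0,\qquad d^{*}\beta=0,
\end{equation}
where the second takes values in the functions in $e^{-\lambda r}C^{2,1/2}$ of integral zero. By (\ref{err}) the left hand sides are $O(\tau)$ at $x=0$. Their derivative at $x$ is within $O(\tau+\Vert x\Vert)$ of a fixed operator ${\cal L}$, obtained by setting $\ep=0$ and replacing $Q$ by
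\begin{equation}\label{lin}
*\left(\tfrac{4}{3}\pi_{1}+\pi_{7}-\pi_{27}\right)\eta-\zeta .
\end{equation}
So the implicit function theorem gives a solution with $\Vert x\Vert=O(\tau)$, provided that ${\cal L}$ is surjective.

To check this, we first show that any decaying form $\varrho$ on $S^{1}\times V_{-}$ is the sum of a closed and a co-closed decaying form. For small $\lambda$ the cokernel of $d+d^{*}$ on decaying forms is the space of bounded solutions of $(d+d^{*})\varsigma=0$. Such a $\varsigma$ is asymptotic to a translation-invariant harmonic form, so $d\varsigma$ decays and integration by parts gives $d\varsigma=d^{*}\varsigma=0$. Hence $d\varrho=(d+d^{*})\varrho'$ for a decaying $\varrho'$. By orthogonality $\varrho-\varrho'$ is closed and $\varrho'$ is co-closed. We can take homogeneous components and average over the circle.

The $27$-component of (\ref{lin}) is $-\pi_{27}(*\eta+\zeta)$, so it can be prescribed, with $\eta,\zeta$ closed and decaying. Adding $dj\wedge\phi_{0}$ to $\zeta$, for a function $j$ with $dj$ decaying, leaves this component alone and changes $d^{*}\beta$ by $-d^{*}dj$. As there is only one end, this can be any function of integral zero in the target. Finally, the Lie derivatives of $(\phi_{0},\psi_{0})$ along $\chi\partial_{r}$ form a closed decaying pair $(\eta,\zeta)$ for which (\ref{lin}) vanishes and $[\iota\eta]=[d(\chi\,d\sigma)]$. Subtracting a multiple of this pair makes $\iota\eta$ trivial in $H^{2}_{c}(V_{-})$. Thus ${\cal L}$ is surjective.

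It remains to estimate $Q=f\psi_{0}+\beta\wedge\phi_{0}$, which we know to be $O(\tau e^{-\lambda r})$. For $r\leq T-1$ the form $\phi_{2}=\phi_{1}+\eta$ is a closed $G_{2}$-structure on $M_{-}$ and $d_{\ep}Q=d_{\ep}\Theta(\phi_{2})$. For any closed $G_{2}$-structure this $5$-form has zero $7$-component \cite{B}. With (\ref{gauge}) this gives an equation
\begin{equation}\label{dirac}
(D+D')(f,\beta)=0\qquad(r\leq T-1),
\end{equation}
where $D(f,\beta)=(d^{*}\beta,\pi_{7}dQ)$ and $D'$ is a first order operator with coefficients $O(\tau)$. Up to non-zero constants $D$ is the Dirac operator $(d^{*}\beta,df+{\rm curl}\,\beta)$ of $S^{1}\times V_{-}$. If $D(f,\beta)=0$ then $f$ and $\beta$ are harmonic. Since the metric is Ricci-flat, there are no non-zero exponentially decaying solutions. So $D$ is bounded below on the H\"older spaces with weight $e^{-\lambda r/2}$, and so is $D+D'$ for small $\tau$. We apply this to $\chi_{T-1}(f,\beta)$. By (\ref{dirac}) its image is supported in $T-2\leq r\leq T-1$, so has weighted norm $O(e^{-\lambda T/2})$. This proves Proposition 4.

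\subsection{Completion of the proof}

For $r\geq2$ the differences $\phi_{1}+\eta-\phi_{\cN}$ and $\psi_{1}+\zeta-\psi_{\cN}$ are the restrictions of closed decaying forms on the end of $M_{-}$. Integrating from infinity gives primitives which are $O(e^{-\lambda r})$. By 4.1 we conclude that, for $T/2\leq r\leq T/2+1$, the pairs $(\phi_{1}+\eta,\psi_{1}+\zeta)$ and $(\phi_{+},\psi_{+})$ differ by the derivatives of forms of size $O(e^{-cT})$. Cutting off these primitives, we get closed forms $\phi,\psi$ on $M$ with $\phi$ positive and
$$\Vert\Theta(\phi)-\psi\Vert_{C^{1}}\leq C\exp(-c\ep^{-19/20}).$$
After an arbitrarily small change in $C^{3}$ we can take them to be smooth.

The volume of $M$ is bounded. Outside $S^{1}\times\{z\leq4\}$ the curvature is bounded and the injectivity radius is at least $c\ep$. Inside we have Proposition 2. So for small $\ep$ item 6 applies, with $\ell=\exp(-C\ep^{-9/10})$ and $\upsilon=\phi-*\psi$. This proves Theorem 1.

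\section{Examples}

\subsection{Fano threefolds}

Let $Y$ be a Fano threefold with $|-K_{Y}|$ free of base points, so that $b_{2}(Y)\leq9$ by the classification \cite{MM}. Let $N$ be $H^{2}(Y;\bZ)$ with the form $y\cdot y'=-K_{Y}yy'$. It is a primitive sublattice of $L=H^{2}(X;\bZ)$, for any smooth anticanonical divisor $X$. Blowing up a smooth curve in $|-K_{Y}|_{X}|$ gives a threefold $Z_{-}$ as in (B), and $-K_{Y}|_{X}$ is the restriction of a K\"ahler class \cite{K}, \cite{CHNP1}. We now write $E$ for the exceptional divisor.

\begin{prop}
Suppose that $F\in N$ satisfies $F\cdot K_{Y}=0$ and $F\cdot F=-8$. Then, after deforming $Y$, hypotheses (A), (B), (C) hold with $Z_{-}$ as above, $\tF$ the pull-back of $F$, and $Z_{+}$ a $\bP^{1}$-bundle over $\bP^{1}\times\bP^{1}$.
\end{prop}

We will take $[\omega_{2}]$ to be a positive multiple of $-K_{Y}|_{X}=E|_{X}$. Since $F$ has degree zero on the curve blown up, $\tF\cup E=0$ and (C) holds. The lattice $N_{0}=N\cap K_{Y}^{\perp}$ is negative definite, and has no vectors of square $-2$ because $-K_{Y}$ is ample. In particular $F$ is primitive.

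Let $\Gamma$ be the lattice with basis $A,B$ and
$$A^{2}=2,\qquad A\cdot B=5,\qquad B^{2}=8 .$$
The even lattice $\Gamma\oplus N$ has signature $(2,b_{2}(Y))$ and rank at most $11$. So it has a primitive embedding in $L$, and the induced embedding of $N$ is equivalent to the given one \cite{Ni}. The vectors
$$f_{1}=2A-F,\qquad f_{2}=B-F$$
are primitive and null, with $f_{1}\cdot f_{2}=2$. Let $k_{1}=a+F$, where $a=a_{1}f_{1}+a_{2}f_{2}$ with $a_{i}>0$ and $a_{1}+a_{2}=1$. Then $k_{1}=2a_{1}A+a_{2}B$ lies in $\Gamma\otimes\bR$. Let $k_{2}$ be a positive multiple of $-K_{Y}$ and let $k_{3}$ be orthogonal to $\Gamma\oplus N$, both with the same square as $k_{1}$.

The points $[k_{1}-ik_{3}]$ form a totally real submanifold of maximal dimension in the period domain of $N$-polarised K3 surfaces. Outside a countable union of proper analytic subsets, every point of that domain is the period of an anticanonical divisor in a deformation of $Y$ (Beauville \cite{Be}; see \cite[Proposition 6.9]{CHNP1}). So for very general $k_{1},k_{3}$ we get such a divisor $X_{-}$, and Yau's theorem gives a hyperk\"ahler triple with $[\omega_{i}]=k_{i}$. Since $k_{3}$ is very general, the Picard lattice of $X_{+}$ is $\Gamma\oplus N_{0}$.

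We claim that on $X_{+}$ the classes $f_{i}$ are nef and $f_{1}+f_{2}$ is ample. We have $(mA+nB)^{2}=2(m+n)(m+4n)$, where the last two factors are congruent modulo $3$. So no vector of $\Gamma$ has square $-2$, $4$ or $6$. Let $x+y\in\Gamma\oplus N_{0}$ be an effective class of square $-2$. Then $y\neq0$, so $y^{2}\leq-4$ and $x^{2}\geq2$. Also $x\cdot k_{1}>0$. Put $j=y\cdot F$ and let $n$ be either $2x\cdot A$ or $x\cdot B$. We must show that $j\leq n$. We know that $n>0$ and
$$j^{2}\leq8x^{2}+16,\qquad n^{2}\geq8x^{2}.$$
If $j>n$ then $2n+1\leq16$, so $x^{2}\leq6$ and hence $x^{2}=2$. This forces $y^{2}=-4$ and $j=5$. But then $(y+F)^{2}=-2$, which is impossible. If $j=n$ for both choices of $n$ then $x=m(2A+B)$ with $m\geq1$, so $x^{2}=36m^{2}$ and $j=18m$. This violates the first inequality, and the claim follows.

Thus $f_{1},f_{2}$ define elliptic pencils and a finite double cover $\pi:X_{+}\rightarrow S=\bP^{1}\times\bP^{1}$. Let ${\cal H}$ be the line bundle with class $F-A$ and let $Z_{+}$ be the bundle of rank one quotients of $\pi_{*}{\cal H}$. It contains $X_{+}$ as a bisection, on which the tautological class $H$ restricts to $F-A$. The class $K_{Z_{+}}+X_{+}$ is pulled back from $S$ and is trivial on $X_{+}$, so it vanishes. Since $F-A$ has degrees $4,3$ on $f_{1},f_{2}$, we have $\det\pi_{*}{\cal H}=3f_{1}+4f_{2}+K_{S}$. So
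$$-K_{Z_{+}}=2H-(3f_{1}+4f_{2})-2K_{S}=2H+f_{1},$$
which restricts to $F$. This verifies (A) and proves the Proposition. Note that restriction identifies $H^{2}(Z_{+};\bZ)$ with $\Gamma\oplus\bZ F$.

\subsection{Some topology}

Write $d(Y)=(-K_{Y})^{3}$ and let $n(F)$ be the nullity of the quadratic form $y\mapsto Fy^{2}$ on $H^{2}(Y;\bR)$.

\begin{prop}
In the situation of Proposition 5, suppose that $H^{3}(Y;\bZ)$ is torsion-free. Then $M$ is $2$-connected and
$$b_{3}(M)=25-b_{2}(Y)+b_{3}(Y)+d(Y)+n(F).$$
If $n(F)=0$ and $K_{Y}$ is primitive then the values of $p_{1}(M)$ on $H_{4}(M;\bZ)$ lie in $28\bZ+2d(Y)\bZ$.
\end{prop}

By the Gysin sequences, $H^{2}(\Sigma)=L/F$, and the groups $H^{2}(M_{+})=\Gamma$ and $H^{2}(M_{-})=N/F$ inject into it. The group $H^{3}(V_{+})$ is $(\Gamma\oplus\bZ F)^{\perp}$, and $H^{3}(V_{-})$ is an extension of $N^{\perp}$ by $H^{3}(Z_{-})$. It follows that $H^{3}(M_{\pm})$ are torsion-free. The Mayer-Vietoris sequence gives $H^{2}(M)=0$ and
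\begin{equation}\label{MV}
0\rightarrow L/(\Gamma\oplus N)\rightarrow H^{3}(M)\rightarrow H^{3}(M_{+})\oplus H^{3}(M_{-})\rightarrow H^{3}(\Sigma).
\end{equation}
So $H^{3}(M)$ is torsion-free and $M$ is $2$-connected.

Any class in $H^{3}(M;\bR)$ has a representative $x$ which on the neck is
$$d\sigma\wedge y_{+}+\theta\wedge y_{-}+x_{0},$$
with $y_{\pm},x_{0}$ pulled back from $X$ and $y_{\pm}$ closed. We can take $[y_{+}]\in\Gamma\otimes\bR$. Integrating $x$ over the circle fibres of $M_{\pm}$ extends $y_{\pm}$ to closed forms on $Z_{\pm}$. For a closed $2$-form $y$ on $Z_{-}$ as in 4.2, Stokes' theorem applied to $\theta\wedge x\wedge y$ on $M_{-}$ gives
$$\int_{Z_{-}}\gamma\wedge y_{-}\wedge y=\pm\int_{X}y_{+}\wedge y=0 .$$
So $[y_{-}]$ lies in the kernel of $\tF\cup$ on $H^{2}(Z_{-};\bR)=H^{2}(Y;\bR)\oplus\bR E$, which has dimension $n(F)+1$. Since $\tF\cup[X_{-}]\neq0$, this class is determined by its restriction to $X$.

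All such pairs $([y_{+}],[y_{-}])$ occur. The class of $d\sigma\wedge y_{+}$ extends over $V_{-}$ because $\Gamma\subset N^{\perp}$. If $\tF\cup[y_{-}]=0$ then $[y_{-}]$ is the fibre integral of a class on the circle bundle over $Z_{-}$. The restriction of that class to $\Sigma$ is pulled back from $P$, and it extends over $V_{+}$ because $y_{-}$ is orthogonal to $\Gamma\oplus\bZ F$. The classes with $[y_{+}]=[y_{-}]=0$ have image $H^{3}(Z_{-})$ in the third group of (\ref{MV}). Thus
$$b_{3}(M)=(20-b_{2}(Y))+2+(n(F)+1)+b_{3}(Z_{-}),$$
and $b_{3}(Z_{-})=b_{3}(Y)+d(Y)+2$.

On $M_{\pm}$ the tangent bundle is the sum of a trivial line bundle and the pull-back of $TZ_{\pm}(-\log X)$, which has $c_{1}=0$ and second Chern class $c_{2}(Z_{\pm})$. On the neck both descriptions give $TX\oplus\bR^{3}$. Using connections pulled back from $Z_{\pm}$, and from $X$ on the neck, we get
$$\int_{M}p_{1}\wedge x=-2\left(c_{2}(Z_{+})\cdot y_{+}+c_{2}(Z_{-})\cdot y_{-}\right).$$
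The class $c_{2}(Z_{+})$ takes the value $24$ on $F=c_{1}(Z_{+})$. It takes the value $4$ on each $f_{i}$, which is a Hirzebruch surface with trivial normal bundle. So it takes the values $14$ on $A$ and $28$ on $B$. The blow-up formula gives $c_{2}(Z_{-})\cdot E=d(Y)$. If $x$ is integral then $[y_{+}]\in\Gamma$ and, under the last hypotheses of the Proposition, $[y_{-}]$ is an integer multiple of $E$. The result follows.

\subsection{Three cases}

\begin{enumerate}
\item Let $Y$ be the product of $\bP^{1}$ with a del Pezzo surface of degree $2$, with exceptional curves $e_{i}$. Take $F=e_{1}+e_{2}-e_{3}-e_{4}$. Then $b_{2}(Y)=9$, $d(Y)=12$ and $n(F)=7$, so $b_{3}(M)=35$.

\item Let $Y$ be the product of $\bP^{1}$ with a del Pezzo surface of degree $4$, and let $h$ be the class of a fibre of the map to $\bP^{1}$. Take $F=h+x$, where $x=e_{3}-e_{1}-e_{2}$. For $y=mh+y'$, with $y'$ a class on the surface, we have
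$$Fy^{2}=(y'+mx)^{2}+3m^{2},$$
using the intersection form of the surface. From this one checks the hypotheses of Proposition 5, and $n(F)=0$. Since $b_{2}(Y)=7$ and $d(Y)=24$ we get $b_{3}(M)=42$. Every twisted connected sum has $b_{2}+b_{3}$ odd \cite{CN}, so $M$ is not one.

\item Let $Y$ be number 2 in the list \cite{MM} of Fano threefolds with $b_{2}=4$. It is the blow-up of the cone over a smooth quadric surface at the vertex and along an elliptic quartic in the quadric, and it has $d(Y)=28$ and $b_{3}(Y)=2$. There is a map $Y\rightarrow\bP^{1}\times\bP^{1}$ with two disjoint sections $D_{1},D_{2}$, each with normal bundle ${\cal O}(-1,-1)$. With the pull-backs $h_{1},h_{2}$ of the rulings these give a basis of $H^{2}(Y;\bZ)$, and $-K_{Y}=2h_{1}+2h_{2}+D_{1}+D_{2}$. For $y=\sum m_{i}h_{i}+\sum s_{i}D_{i}$,
$$y^{3}=\sum_{i}\left(6m_{1}m_{2}s_{i}-3(m_{1}+m_{2})s_{i}^{2}+2s_{i}^{3}\right).$$
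Take $F=h_{1}-h_{2}+D_{1}-D_{2}$. Then
$$Fy^{2}=2(s_{1}+s_{2})(m_{2}-m_{1})+2(s_{1}-s_{2})(s_{1}+s_{2}-m_{1}-m_{2}).$$
This form is non-degenerate, and it gives $FK_{Y}^{2}=0$ and $-K_{Y}F^{2}=-8$. So $b_{3}(M)=51$ and $p_{1}(M)$ takes values in $28\bZ$.
\end{enumerate}

The first Pontryagin class of a $7$-manifold takes the value $\pm48$ on any K3 surface with trivial normal bundle, and there is such a surface in the neck of every twisted or extra-twisted connected sum. So the third case gives the following.

\begin{cor}
There is a closed $2$-connected manifold with holonomy $G_{2}$ and $b_{3}=51$ whose first Pontryagin class is divisible by $28$ modulo torsion. It contains no K3 surface with trivial normal bundle, and it is not diffeomorphic to any twisted or extra-twisted connected sum.
\end{cor}

The conic bundle structure was used only in Section 3. The neck and the other half need only that $[\omega_{1}]$ extends to $Z_{+}$.

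\begin{question}
Does Theorem 1 hold for any simply connected $Z_{+}$, if $F$ is primitive and $[\omega_{1}]$ is the restriction of a K\"ahler class on $Z_{+}$?
\end{question}

\end{document}
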